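# Sobolev differentiability for fully nonlinear elliptic equations: a gain beyond the Hölder exponent, and the failure of $W^{2,1}$ regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pimentel, Santos and Teixeira proved that solutions of a uniformly elliptic equation $F(D^2u)=f\in L^p$, $p>d$, lie in $W^{1+\varepsilon,p}$ for every $\varepsilon$ below the gradient Hölder exponent of the homogeneous equation. We go strictly beyond that exponent, allow $p$ down to Escauriaza's exponent, and identify the exact threshold in terms of the homogeneous equation. We then show that no gain can be independent of the ellipticity constants. For $d\ge96$ and every $\varepsilon>0$, some uniformly elliptic equation $F(D^2u)=0$ has a viscosity solution outside $W^{1+\varepsilon,1}_{\rm loc}$. In particular, the Hessian of a solution need not be a measure.

## 1. Introduction

Let $\mathcal M^\pm$ be the Pucci operators: $\mathcal M^+(M)=\Lambda\operatorname{tr}M^+-\lambda\operatorname{tr}M^-$ and $\mathcal M^-(M)=-\mathcal M^+(-M)$. An operator $F$ on symmetric $d\times d$ matrices is *$(\lambda,\Lambda)$-elliptic* if
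$$\mathcal M^-(M-N)\le F(M)-F(N)\le \mathcal M^+(M-N).$$
We normalize $F(0)=0$ and consider
$$F(D^2u)=f\quad\text{in }B_1\subset\mathbb R^d. \tag{1.1}$$
Solutions are bounded $L^p$-viscosity solutions [CCKS]. For continuous $f$ these are the usual viscosity solutions. Solutions with $f=0$ are called *$F$-harmonic*. Three known exponents appear below.

- $\alpha_0\in(0,1)$ is any exponent for which all $F$-harmonic functions satisfy $\|h\|_{C^{1,\alpha_0}(B_{1/2})}\le C\|h\|_{L^\infty(B_1)}$. One can take $\alpha_0$ and $C$ depending only on $d,\lambda,\Lambda$ [CC, Corollary 5.7].
- $\varepsilon_0(d,\lambda,\Lambda)\in(0,1)$ is an exponent in Lin's $W^{2,\varepsilon}$ estimate, (K3) below.
- $p_0(d,\lambda,\Lambda)\in[d/2,d)$ is Escauriaza's exponent [E].

### Previous results

Pimentel, Santos and Teixeira [PST, Theorem 1] proved interior $W^{1+\varepsilon,p}$ estimates for (1.1) when $p>d$ and $\varepsilon<\alpha_0$. Alcantara and Santos [AS] gave a boundary version. Zhang, Ma and Zhang [ZMZ] gave a nonlocal analogue, which for general operators also stops at the Hölder exponent. For $p_0<p\le d$, Święch [S] proved $W^{1,q}$ estimates. There are $W^{2,p}$ estimates when the homogeneous equation already has second-order estimates [CC, LZ].

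In the other direction, Nadirashvili and Vlăduţ constructed singular solutions in dimensions $d\ge5$, showing that $C^{1,\alpha}$ regularity is optimal in the Hölder scale [NV, NTV]. These solutions are homogeneous and belong to $W^{2,5}_{\rm loc}$. Chu's solutions with large singular sets [Ch] are $C^{1,1}$. Le, Sun and Tran [LST] disproved $W^{1,1}$ estimates for *linear* equations with measurable coefficients. Optimality in the Sobolev scale is described as largely open in [PST]. To my knowledge, no $F$-harmonic function outside $W^{2,1}_{\rm loc}$, or even $W^{2,2}_{\rm loc}$, was known.

### New results

For $1\le q<\infty$, let $\varepsilon_F(q)$ be the supremum of the $\varepsilon\in(0,1)$ for which there is a constant $C$ such that
$$\|h\|_{W^{1+\varepsilon,q}(B_{1/2})}\le C\|h\|_{L^\infty(B_1)}\quad\text{for all $F$-harmonic }h. \tag{1.2}$$

**Theorem A.** *Let $F$ be $(\lambda,\Lambda)$-elliptic, $p_0<p<\infty$ and $1\le q<\infty$.*

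*(i) We have*
$$\varepsilon_F(q)\ \ge\ \min\Big\{1,\ \alpha_0+\frac{(2-\alpha_0)\varepsilon_0}{q}\Big\}\ >\ \alpha_0 .$$

*(ii) If $0<\varepsilon<\min\{\varepsilon_F(q),\,1-\frac dp+\frac dq\}$, then every solution of (1.1) satisfies*
$$\|u\|_{W^{1+\varepsilon,q}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^p(B_1)}\big). \tag{1.3}$$
*The estimate fails for every $\varepsilon\in(0,1)$ larger than this minimum.*

When $\varepsilon$ is also below the explicit bound in (i), $C$ depends only on $d,\lambda,\Lambda,p,q,\varepsilon$ and the $C^{1,\alpha_0}$ estimate. Taking $q=p$, the range $p>d$, $\varepsilon<\alpha_0$ of [PST] becomes
$$p>p_0,\qquad \varepsilon<\min\{1,\ \alpha_0+(2-\alpha_0)\varepsilon_0/p\}.$$

**Theorem B.** *There are absolute constants $C_0$ and $K_0>e^{C_0}$ with the following property. Let $d\ge96$ and $\Lambda/\lambda\ge K_0$, and put $\bar\varepsilon=C_0/\log(\Lambda/\lambda)$. Then there are a $(\lambda,\Lambda)$-elliptic operator $F$ and an $F$-harmonic function $u$ in $B_1$ such that:*

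*(i) $u\notin W^{1+\varepsilon,q}_{\rm loc}(B_1)$ for all $\varepsilon\in[\bar\varepsilon,1]$ and $q\ge1$, and $Du\notin BV_{\rm loc}(B_1)$;*

*(ii) the set where $u$ has no second-order Taylor expansion has Hausdorff dimension at least $d-\bar\varepsilon$.*

Thus, in these dimensions, the best universal gain of differentiability is positive but tends to zero as $\Lambda/\lambda\to\infty$, for every integrability exponent. Chu [Ch] proved that the set in (ii) always has codimension at least some $c(d,\lambda,\Lambda)>0$. By (ii), this constant must also tend to zero.

The dimension $96$ and the logarithmic rate are not claimed to be optimal. The operator $F$ is Lipschitz, and we do not claim that it is $C^1$.

### Ideas taken from elsewhere

Applying Lin's estimate to $Du$ is the idea behind the $W^{3,\varepsilon}$ estimate of Armstrong, Silvestre and Smart [ASS]. Comparison with $F$-harmonic functions is Caffarelli's method [CC]. The criterion that a function solves an elliptic equation when differences of its Hessians are uniformly indefinite is due to Nadirashvili and Vlăduţ [NTV]. Chu [Ch] preserves this property under gluing by means of a background cubic, and defines $F$ by a minimum formula like ours. Keeping a Hessian indefinite by leaving some directions almost unperturbed is the mechanism of [LST]. Our overlapping waves are reminiscent of Pliś's counterexample to unique continuation [P].

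## 2. Proof of Theorem A

Write $\Delta^2_yv(x)=v(x+y)+v(x-y)-2v(x)$. Let $\mathcal S$ be the class of continuous viscosity solutions of $\mathcal M^-(D^2v)\le0\le\mathcal M^+(D^2v)$. We use the following known facts. Interior estimates transfer to other pairs of concentric balls by scaling and covering.

**(K1)** The Dirichlet problem for $F(D^2h)=0$ in a ball is solvable for continuous data and obeys the comparison principle. If $h$ is $F$-harmonic and $\ell$ is affine, then $h-\ell\in\mathcal S$ and $\partial_ih\in\mathcal S$. See [CIL] and [CC, Chapters 2 and 5].

**(K2)** If $v\in\mathcal S$ in $B_{2r}$, then $\sup_{B_r}|v|\le Cr^{-d}\int_{B_{2r}}|v|$ [CC, Theorem 4.8].

**(K3)** If $v\in\mathcal S$ and $|v|\le1$ in $B_1$, then $\Theta(x)=\sup_{0<|y|\le1/4}|\Delta_y^2v(x)|/|y|^2$ satisfies $|\{\Theta>t\}\cap B_{1/2}|\le Ct^{-\varepsilon_0}$. See [L], [CC, Chapter 7] and [ASS].

**(K4)** If $p>p_0$ and $f\in L^p(B_r)$, there is $\varphi\in W^{2,p}_{\rm loc}(B_r)\cap C(\overline B_r)$, zero on $\partial B_r$, with $\mathcal M^-(D^2\varphi)\ge|f|$ a.e. and $\|\varphi\|_\infty\le Cr^{2-d/p}\|f\|_{L^p(B_r)}$ [CCKS, Section 3].

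**(K5)** Let $0<s<s'<2$, $s\ne1$, and let $r_0>0$ be small. Then
$$\|v\|_{W^{s,q}(B_{1/2})}\le C\Big(\|v\|_{L^q(B_{3/4})}+\sup_{0<|y|\le r_0}|y|^{-s'}\|\Delta^2_yv\|_{L^q(B_{3/4})}\Big).$$
Conversely, $v\in W^{s,q}_{\rm loc}$ implies $\|\Delta_y^2v\|_{L^q(K)}=O(|y|^s)$ on compact sets $K$. These are the Besov embeddings $B^{s'}_{q,\infty}\subset W^{s,q}\subset B^s_{q,\infty}$ [T].

### Proof of (i)

Let $h$ be $F$-harmonic with $|h|\le1$, and let $v=\partial_ih$. By the $C^{1,\alpha_0}$ estimate, (K1) and (K3), for $x\in B_{3/4}$ and small $y$,
$$|\Delta_y^2v(x)|\le C\min\{|y|^{\alpha_0},\,\Theta(x)|y|^2\},\qquad |\{\Theta>t\}\cap B_{3/4}|\le Ct^{-\varepsilon_0}.$$
Since $q>\varepsilon_0$,
$$\int_{B_{3/4}}|\Delta^2_yv|^q\le C\int_0^{|y|^{\alpha_0}}t^{q-1}\big(t/|y|^2\big)^{-\varepsilon_0}\,dt\le C|y|^{\alpha_0q+(2-\alpha_0)\varepsilon_0}.$$
Now apply (K5) to $v$. ∎

### Proof of (ii)

Choose $\varepsilon<\varepsilon_1<\varepsilon_2<1$ such that (1.2) holds for $\varepsilon_2$ and $\varepsilon_1\le1-\frac dp+\frac dq$. Set
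$$\mathcal E_u(x,r)=\inf_{\ell\text{ affine}}\|u-\ell\|_{L^\infty(B_r(x))},\qquad m(x,r)=r^{2-d/p}\|f\|_{L^p(B_r(x))}.$$

*Step 1: the homogeneous equation.* Let $h$ be $F$-harmonic in $B_1$. Let $\vartheta\le1/8$, $x\in B_{1/4}$ and $B=B_{2\vartheta}(x)$. By (K2) and Poincaré's inequality,
$$\mathcal E_h(x,\vartheta)^q\le C\vartheta^{q-d}\int_B|Dh-(Dh)_B|^q\le C\vartheta^{(1+\varepsilon_2)q-d}\int_B\int_B\frac{|Dh(a)-Dh(b)|^q}{|a-b|^{d+\varepsilon_2q}}\,da\,db .$$
Integrate in $x$ and apply (1.2) to $h-\ell$. This gives
$$\|\mathcal E_h(\cdot,\vartheta)\|_{L^q(B_{1/4})}\le C\vartheta^{1+\varepsilon_2}\mathcal E_h(0,1), \tag{2.1}$$
with $C$ independent of $\vartheta$.

*Step 2: comparison.* Let $B_r(x)\Subset B_1$. Let $h$ be $F$-harmonic in this ball with $h=u$ on its boundary, and take $\varphi$ from (K4). Since $W^{2,p}$ test functions are allowed for $u$, ellipticity shows that $u+\varphi$ is a subsolution of $F=0$ and $u-\varphi$ is a supersolution. Hence $|u-h|\le Cm(x,r)$. The rescaled form of (2.1) gives
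$$\Big(\frac1{|B_{r/4}|}\int_{B_{r/4}(x)}\mathcal E_u(y,\vartheta r)^q\,dy\Big)^{1/q}\le C\vartheta^{1+\varepsilon_2}\mathcal E_u(x,r)+Cm(x,r). \tag{2.2}$$

*Step 3: iteration.* Extend $f$ by zero. We have $\|m(\cdot,r)\|_{L^p}\le Cr^2\|f\|_p$ by Fubini's theorem, and $\|m(\cdot,r)\|_{L^\infty}\le r^{2-d/p}\|f\|_p$. Hölder's inequality gives, both for $q\le p$ and for $q>p$,
$$\|m(\cdot,r)\|_{L^q(B_1)}\le Cr^{1+\varepsilon_1}\|f\|_p\qquad(r\le1).$$
Put $r_n=\vartheta^n/8$ and $\Omega_n=\|\mathcal E_u(\cdot,r_n)\|_{L^q(B_{3/4+r_n/2})}$. Take the $L^q$ norm of (2.2), with $r=r_n$, over $x\in B_{3/4+r_n/2}$. Since $r_{n+1}/2+r_n/4\le r_n/2$, Fubini's theorem yields
$$\Omega_{n+1}\le C\vartheta^{1+\varepsilon_2}\Omega_n+Cr_n^{1+\varepsilon_1}\|f\|_p .$$
Fix $\vartheta$ with $C\vartheta^{\varepsilon_2-\varepsilon_1}\le\frac12$. Then $\Omega_n\le Cr_n^{1+\varepsilon_1}(\|u\|_\infty+\|f\|_p)$. Since $|\Delta_y^2u(x)|\le4\mathcal E_u(x,r_n)$ for $|y|\le r_n$, (K5) gives (1.3).

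*Step 4: optimality.* For $\varepsilon>\varepsilon_F(q)$, (1.3) fails by definition. For the other threshold, take $u=\psi(\cdot/r)$ with $0\ne\psi\in C_c^\infty(B_{1/2})$, and $f=F(D^2u)$. As $r\to0$, the right side of (1.3) is $O(r^{d/p-2})$ and the left side is at least $cr^{d/q-1-\varepsilon}$. So (1.3) forces $\varepsilon\le1-\frac dp+\frac dq$. ∎

## 3. The building block for Theorem B

The solution will be a sum of rescaled copies of a function $G_e(x,y)$ supported in a thin plate $\{|x|\le1,\ |y|\le R\}$. This function consists of a slowly varying part and two groups of waves in $y$. Where both groups are present, differences of Hessians of $G_e$ are indefinite (Lemma 2). Where one group is absent, $G_e$ is almost flat in the corresponding directions, and the previous generation supplies the indefiniteness (Lemma 3). The parameter $e$ is a label recording the ancestry of a plate.

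Put $k=48$ and write $z=(x,y)\in\mathbb R^k\times\mathbb R^k$. Let $I_1=\{1,\dots,24\}$ and $I_2=\{25,\dots,48\}$, and let $D_j^2$ denote the Hessian in the variables $(x_i)_{i\in I_j}$. We also use a slow variable $\eta\in\mathbb R^k$ and a label $e\in\mathbb R^{128}$, and write $\xi=(x,\eta,e)$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$.

Constants are chosen in the order $\gamma,\kappa,r_1,\beta,\varrho,\omega$, and then $R$ is any sufficiently large number. **The constants $c,C>0$ never depend on $R$, nor on a parameter that has not yet been fixed.**

### 3.1 Indefinite matrices

Let $|M|$ be the Frobenius norm, and set
$$\mathfrak h(M)=\min\{\lambda_{\max}(M),-\lambda_{\min}(M)\}.$$
So $M$ is indefinite exactly when $\mathfrak h(M)>0$. The function $\mathfrak h$ is even, positively homogeneous and $1$-Lipschitz. It does not increase on passing to a principal submatrix. For an $n\times n$ matrix,
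$$|\operatorname{tr}M|\le\tfrac12|M|\quad\Longrightarrow\quad\mathfrak h(M)\ge|M|/(4n), \tag{3.1}$$
because then $\operatorname{tr}M^+$ and $\operatorname{tr}M^-$ are both at least $|M|/4$.

**Lemma 1.** *Let $V=\mathbb R^{2k}$ or $V=\mathbb R^{2k}\times\mathbb T^k$. Let $\Psi(v,e)$ be a $C^1$ map from $V\times\mathbb R^{128}$ to symmetric matrices, vanishing for $v$ outside a compact set. Assume that*

*(a) $\Psi(0,0)-\Psi(v,0)$ is indefinite for every $v\ne0$;*

*(b) $D\Psi(0,0)$ maps nonzero vectors to indefinite matrices.*

*Then there are $r,c>0$ such that*
$$\mathfrak h\big(\Psi(v,e)-\Psi(v',e')\big)\ge c\min\{1,\operatorname{dist}((v,e),(v',e'))\}$$
*whenever $(v,e)$ is within distance $r$ of $(0,0)$, $v'\in V$ and $|e'|\le r$.*

*Proof.* By (b) and continuity of $D\Psi$, the inequality holds when both points lie in a small ball about $(0,0)$, say of radius $2r'$. By (a) and compactness, $\mathfrak h(\Psi(0,0)-\Psi(v',0))$ has a positive lower bound on $\{\operatorname{dist}(v',0)\ge r'\}$. By uniform continuity, half of this bound holds for $\Psi(v,e)-\Psi(v',e')$ once $r\le r'$ is small. ∎

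### 3.2 The slow part

**A cubic.** Fix $j\in\{1,2\}$ and split $I_j$ into eight triples. Of the $276$ monomials $x_ax_b$ with $a<b$ in $I_j$, exactly $252$ have $a,b$ in different triples. Assign a different one of these, $Q_{j,t}$, to each variable $t$ among the $x_i$ ($i\notin I_j$) and the coordinates of $\eta$, $e$ and $y$. This is possible because $24+48+128+48=248$. Define
$$P(\xi)=\sum_{j=1}^2\Big(\sum_{\text{triples in }I_j}x_ax_bx_c+\sum_t t\,Q_{j,t}(x)\Big),\qquad Q_l=Q_{1,y_l}+Q_{2,y_l},$$
where $t$ runs over the coordinates of $\xi$ other than $(x_i)_{i\in I_j}$.

The matrix $D_x^2P(\xi)$ is linear in $\xi$ and has zero diagonal. In $D_j^2P(\xi)$, each coordinate of $\xi$ occupies its own symmetric pair of entries, so
$$|D_j^2P(\xi)|=\sqrt2\,|\xi|.$$
The constant matrices $D_j^2Q_l$, $1\le l\le k$, occupy further distinct pairs of off-diagonal entries.

**A bump.** Let $\phi(s)=(1-s)_+^4$ and
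$$g_0(x,\eta)=\tfrac12\,\phi(|x|^2+|\eta|^2)\sum_{i=1}^k(-1)^ix_i^2 .$$
This function is even and $C^3$. We claim that $(-1)^i\partial_{x_i}^2g_0$ equals $1$ at the origin and is smaller than $1$ everywhere else.

Indeed, with $s=|x|^2+|\eta|^2$,
$$1-(-1)^i\partial_{x_i}^2g_0=1-\phi-4a\phi'-b(\phi'+2a\phi''),$$
where $a=x_i^2\in[0,s]$ and $b=(-1)^i\sum_l(-1)^lx_l^2\in[-s,s]$. The right side is affine in each of $a$ and $b$, so it suffices to check the four corners for $0<s<1$. The corners $(0,s)$ and $(s,-s)$ give positive values because $\phi'\le0\le\phi''$. With $t=1-s$, the corners $(0,-s)$ and $(s,s)$ give
$$6s^2t^2+4s^3t+s^4\qquad\text{and}\qquad st(24t^2-18st+4s^2)+s^4 .$$
Both are positive, which proves the claim.

Take $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{1/2}\subset\mathbb R^{2k}$, and put
$$g(\xi)=g_0(x,\eta)+\gamma\,\zeta(x,\eta)P(\xi).$$
Fix $\gamma>0$ so small that the diagonal of $D_j^2g(0)-D_j^2g(x,\eta,0)$ has entries of both signs for every $(x,\eta)\ne0$. On $B_{1/2}$ this is automatic, because $P$ does not affect the diagonal. Elsewhere it follows from the claim by compactness. Since $D^3g_0(0)=0$, the differential of $D_x^2g$ at $0$ is $\gamma D_x^2P$. So Lemma 1 applies to $D_j^2g$.

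Let $J=\operatorname{diag}(1099,-1,\dots,-1)$, of size $24\times24$. Let $\mathcal H$ be the space of symmetric matrices whose diagonal part is a multiple of $J$. Every nonzero element of $\mathcal H$ is indefinite, so $\mathfrak h\ge c_H|\cdot|$ on $\mathcal H$ for some $c_H>0$. Put
$$\kappa=\min\{c_H/2,\ 1/(10k^2)\}.$$
Fix $r_1\in(0,1)$ so small that, for $j=1,2$,
$$\mathfrak h\big(D_j^2g(\xi)-D_j^2g(\xi')\big)\ge c\min\{1,|\xi-\xi'|\}\qquad\text{if }|\xi|,|e'|\le r_1, \tag{3.2}$$
$$\big|D_x^2g(\xi)-D_x^2g(\xi')-\gamma D_x^2P(\xi-\xi')\big|\le\kappa\gamma|\xi-\xi'|\qquad\text{if }|\xi|,|\xi'|\le r_1. \tag{3.3}$$

### 3.3 The waves

Let $\ell=r_1/12$, and let $\nu\in\mathbb R^k$ be the unit vector with $\nu_1=\nu_{25}=1/\sqrt2$. For $l\in I_j$ define
$$s_l(x)=\big(1.01-|x/\ell-(-1)^j\nu|^2\big)_+,\qquad\rho_l=s_l^{12}.$$
The support of $\rho_l$ is a closed ball $K_j\subset B_{r_1/4}$. With $v=x/\ell-(-1)^j\nu$,
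$$\ell^2D^2\rho_l=528\,s_l^{10}\,v\otimes v-24\,s_l^{11}I.$$
In particular, the matrices $D_j^2\rho_l(0)$, for $j=1,2$ and $1\le l\le k$, all equal the same positive multiple of $J$.

The lens $K_1\cap K_2$ contains $0$ in its interior and lies in the open set
$$U_0=\{x:\ 0.98<|x/\ell\pm\nu|^2<1.02\text{ for both signs}\}.$$
On $U_0$ we have $s_l\le0.03$, and therefore
$$cs_l^{10}\le\Delta\rho_l\le Cs_l^{10},\qquad \Delta\rho_l\ge\rho_l,\qquad|D^2\rho_l|\le2\Delta\rho_l,\qquad|D\rho_l|\ge cs_l^{11}. \tag{3.4}$$

Take $\zeta_1\in C_c^\infty(\operatorname{int}(K_1\cap K_2))$ equal to $1$ near $0$, and put $\sigma_l=\zeta_1Q_l$. Take $\chi\in C_c^\infty(B_\ell)$ with $\chi(0)=1$. For small $\beta>0$ and $R\ge1$, define
$$\mathcal G(\xi,y)=g(\xi)+\beta\chi(\eta)\sum_{l=1}^k\big(\rho_l(x)\cos y_l+\beta\sigma_l(x)\sin y_l\big),$$
$$G_e(x,y)=\mathcal G\big((x,y/R,e),\,y\big).$$
The function $G_e$ is supported in the plate $\Pi=\overline B_1\times\overline B_R$. The waves with $l\in I_j$ are supported in $\Pi_j=K_j\times\overline B_{\ell R}$. For $|e|\le1$, all derivatives of $G_e(z)$ in $(z,e)$ of order at most three are bounded independently of $R$.

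Given $(z,e)$ and $(z',e')$, we write
$$\xi=(x,y/R,e),\qquad\xi'=(x',y'/R,e'),\qquad\delta=\min\{1,|\xi-\xi'|\}.$$

### 3.4 Two estimates

**Lemma 2.** *Let $\beta$ be sufficiently small and $R\ge R_0(\beta)$. Suppose that $|e|,|e'|\le r_1/4$ and that $\{z,z'\}$ meets both $\Pi_1$ and $\Pi_2$. Then $M=D^2G_e(z)-D^2G_{e'}(z')$ satisfies*
$$\mathfrak h(M)\ge cR^{-1/5}\delta .$$

*Proof.* At least one of $\xi,\xi'$ lies in $B_{r_1/2}$. Fix $\delta_*\in(0,r_1/2)$ such that every point within distance $\delta_*$ of both $K_1$ and $K_2$ lies in $U_0$. If $\delta\ge\delta_*$, then (3.2) gives $\mathfrak h(M)\ge c\delta-C\beta\ge c\delta/2$ for small $\beta$.

So assume $0<\delta<\delta_*$. Then $\xi,\xi'\in B_{r_1}$, $x,x'\in U_0$, and $|(z,e)-(z',e')|\le R\delta$.

*Notation.* Write $[f]=f(z,e)-f(z',e')$, and put
$$A_l=\beta[\chi\cos y_l],\qquad B_l=\beta[\chi\sin y_l],\qquad\text{so that }\ |A_l|+|B_l|\le C\beta R\delta.$$
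Let $x^l\in\{x,x'\}$ be a point at which $s_l$ is larger, and let $t_l=s_l(x^l)$. Then $|[\rho_l]|\le Ct_l^{11}\delta$. Call $l$ *active* if $t_l^{10}\ge1/R$. For active $l$, put
$$b_l=\frac{\Delta\rho_l(x^l)}{\rho_l(x^l)},\qquad\text{so that }\ 1\le b_l\le Ct_l^{-2}\le CR^{1/5}.$$

If $x$ or $x'$ lies in $\operatorname{supp}\zeta_1$, put $E=\beta\sum_l(|A_l|+|B_l|)$. In this case $t_l\ge c$ for every $l$, so every $l$ is active and $b_l\le C$. Otherwise put $E=0$. In that case the terms containing $\sigma_l$ do not contribute to $M$.

*The entries of $M$.* For a function $f$ of $x$,
$$\beta[f\chi\cos y_l]=A_lf(x^l)+O(\beta|[f]|),$$
and likewise with $\sin y_l$ and $B_l$. Also, $\partial_{y_l}G_e$ corresponds to $(\partial_{y_l}+R^{-1}\partial_{\eta_l})\mathcal G$. If $R^{-4/5}\le\beta$, we obtain
$$M_{xx}=[D_x^2g]+\sum_{l\text{ active}}A_lD^2\rho_l(x^l)+O(\beta\delta+E), \tag{3.5}$$
$$M_{xy_l}=-B_lD\rho_l(x^l)+O(\beta\delta+E), \tag{3.6}$$
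$$b_lM_{y_ly_l}=-A_l\Delta\rho_l(x^l)+O(\beta\delta+E)\qquad(l\text{ active}). \tag{3.7}$$
The errors are accounted for as follows.

- In all three formulas, the terms containing $\sigma_l$ contribute $O(\beta\delta+E)$.
- In (3.5), an inactive index contributes at most $C|A_l|t_l^{10}+C\beta\delta\le C\beta\delta$.
- In (3.6), the term with an $\eta$-derivative is $O(R^{-1}\delta+R^{-1}\beta R\delta)$.
- In (3.7), before multiplication by $b_l$, the term with no $\eta$-derivative is $-A_l\rho_l(x^l)+O(\beta t_l^{11}\delta)$, and the term with one is $O(\beta t_l^{11}\delta)$, apart from their $\sigma_l$ parts. The term with two $\eta$-derivatives is $O(\delta/R)$. Finally, $b_lt_l^{11}\le C$ and $b_l/R\le C\beta$.

*A weighted trace.* Form $\widetilde M$ by restricting $M$ to the variables $x$ and the active $y_l$, and multiplying the row and the column of each such $y_l$ by $\sqrt{b_l}$. For active $l$, (3.6) and (3.7) give
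$$\max\big\{|A_l|\Delta\rho_l(x^l),\ |B_l||D\rho_l(x^l)|\big\}\le|\widetilde M|+C(\beta\delta+E). \tag{3.8}$$
If $E\ne0$, then all $t_l\ge c$, so (3.4) and (3.8) give $E\le C\beta(|\widetilde M|+\beta\delta+E)$. Hence, for small $\beta$, we always have
$$E\le C\beta(|\widetilde M|+\delta).$$

By (3.3), $|[D_x^2g]|\ge\gamma\delta$. Combining (3.5), (3.8) and $|D^2\rho_l|\le2\Delta\rho_l$, we get
$$\gamma\delta\le(2k+1)|\widetilde M|+C\beta(|\widetilde M|+\delta).$$
So $\gamma\delta\le3k|\widetilde M|$ for small $\beta$.

In $\operatorname{tr}\widetilde M$, the terms $A_l\Delta\rho_l(x^l)$ from (3.5) and (3.7) cancel. Since $D_x^2P$ is traceless, (3.3) gives, for small $\beta$,
$$|\operatorname{tr}\widetilde M|\le k\kappa\gamma\delta+C\beta(|\widetilde M|+\delta)\le(3k^2\kappa+C\beta)|\widetilde M|\le\tfrac12|\widetilde M| .$$
By (3.1), $\mathfrak h(\widetilde M)\ge c\delta$. Removing the weights costs at most a factor $CR^{1/5}$. ∎

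**Lemma 3.** *For sufficiently small $\beta$ there are $\varrho\in(0,r_1/4]$ and $c>0$, depending on $\beta$ but not on $R$, with the following property. Let*
$$\Pi^*=\{|x|\le3\varrho,\ \ |y|\le3\varrho R,\ \ \operatorname{dist}(y,2\pi\mathbb Z^k)\le3\varrho\}\subset\Pi .$$
*For $z\in\Pi^*$, $z'\in\mathbb R^{2k}$, $|e|,|e'|\le\varrho$ and $j=1,2$,*
$$\mathfrak h\big(D_j^2G_e(z)-D_j^2G_{e'}(z')\big)\ge c\,\hat\delta,\qquad\text{where }\ \hat\delta=\delta+\min\{|z-z'|,1/R\}. \tag{3.9}$$
*Moreover, $\partial_{x_2}^2G_e\ge\frac12$ on $\Pi^*$.*

*Proof.* We apply Lemma 1 to $\Psi=D_j^2\mathcal G$, with $v=(x,\eta,y)\in\mathbb R^{2k}\times\mathbb T^k$. This map does not involve $R$. Write it as $\Psi(\xi,y)$, and put
$$Y(y)=\Psi(0,y)-\Psi(0,0)=\beta\sum_l(\cos y_l-1)D_j^2\rho_l(0)+\beta^2\sum_l\sin y_l\,D_j^2Q_l .$$
The matrices $Y(y)$ and $D_j^2P(\xi)$ lie in $\mathcal H$ and are orthogonal. Since all $D_j^2\rho_l(0)$ equal the same nonzero diagonal matrix,
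$$|Y(y)|\ge c\beta^2\sum_l(1-\cos y_l+|\sin y_l|)\ge c\beta^2\operatorname{dist}(y,2\pi\mathbb Z^k).$$
For $|\xi|\le r_1$, (3.3) gives
$$\big|\Psi(\xi,y)-\Psi(0,0)-\gamma D_j^2P(\xi)-Y(y)\big|\le(\kappa\gamma+C\beta)|\xi|.$$
Hence, for small $\beta$,
$$\mathfrak h\big(\Psi(\xi,y)-\Psi(0,0)\big)\ge c_H\big(2\gamma^2|\xi|^2+|Y(y)|^2\big)^{1/2}-(\kappa\gamma+C\beta)|\xi|\ge\frac{c_H}4\big(\gamma|\xi|+|Y(y)|\big).$$
This proves hypothesis (a) for $|(x,\eta)|\le r_1$. Letting $(\xi,y)\to0$ along rays proves (b). For $|(x,\eta)|>r_1$, (a) follows from (3.2) when $\beta$ is small.

By Lemma 1, for small $\varrho$ the left side of (3.9) is at least
$$c\min\{1,\ |\xi-\xi'|+\operatorname{dist}(y-y',2\pi\mathbb Z^k)\}.$$
The sum inside the minimum is at least $|z-z'|$ if $|y-y'|\le1$, and at least $1/R$ otherwise. This proves (3.9).

Finally, $\partial_{x_2}^2\mathcal G(0,0)=1+O(\beta)$, so the last assertion follows by continuity after decreasing $\varrho$. ∎

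We now fix $\beta$ and $\varrho$ so that both lemmas hold.

## 4. Proof of Theorem B

### 4.1 Plates and labels

Let $\tau=\varrho/R$, and define the alphabet
$$\mathcal A=\{2\pi i+3\tau i':\ i,i'\in\mathbb Z^k,\ |2\pi i|\le\varrho R,\ |3\tau i'|\le\varrho\}\subset\mathbb R^k .$$
For large $R$ this set is $3\tau$-separated, and $cR^{96}\le\#\mathcal A\le CR^{96}$. In particular,
$$\#\mathcal A\cdot\tau^{96}\ge c_1 \tag{4.1}$$
for some $c_1\in(0,1)$ independent of $R$.

Let $U(x,y)=(y,x)$. For $b\in\mathcal A$, define the similarity
$$S_bz=(0,b)+\tau Uz .$$
The sets $S_b\Pi=\overline B_\varrho\times\overline B_\tau(b)$ are pairwise disjoint and contained in $\Pi^*$. For a word $a=a_1\cdots a_n$ put $S_a=S_{a_1}\circ\dots\circ S_{a_n}$, and call $S_a\Pi$ a *plate of level $n$*. Plates of the same level are disjoint.

Put $\theta=c_2R^{-3/4}$. Since $128\cdot\frac34=96$, for a small constant $c_2$ we can choose $3\theta$-separated points $v_b\in B_{\varrho/2}\subset\mathbb R^{128}$, one for each $b\in\mathcal A$. Define labels by
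$$e(\emptyset)=0,\qquad e(ab)=\theta e(a)+v_b .$$
Then $|e(a)|\le\varrho$ for every word $a$, and
$$|e(ab)-e(a'b')|\ge\theta\quad\text{whenever }b\ne b'. \tag{4.2}$$

Let $\omega\in(0,1)$ be a small constant, to be fixed independently of $R$, and let $\mu=\omega/\tau$. Define
$$w_n=(\omega\tau)^n\sum_{a\in\mathcal A^n}G_{e(a)}\circ S_a^{-1},\qquad u_N=\sum_{n=0}^Nw_n,\qquad u=\sum_{n=0}^\infty w_n .$$
We have
$$|w_n|\le C(\omega\tau)^n,\qquad|D^2w_n|\le C\mu^n. \tag{4.3}$$
Each $u_N$ is $C^3$, and $u_N\to u$ uniformly.

### 4.2 Differences of Hessians are uniformly indefinite

**Proposition 4.** *One can fix $\omega$ so that the following holds for all large $R$. For every $N$ and all $X,X'\in B_{3\varrho}\subset\mathbb R^{96}$, the matrix $M=D^2u_N(X)-D^2u_N(X')$ satisfies*
$$\mathfrak h(M)\ge cR^{-2}|M| .$$

*Proof.* Note that $B_{3\varrho}\subset\Pi^*$. Let $n\le N$ be the largest level at which at least one of the two points lies in a plate. By symmetry, assume that $X$ does.

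For $m\le n$, let $(z_m,e_m)=(S_a^{-1}X,e(a))$, where $S_a\Pi$ is the plate of level $m$ containing $X$. Define $(z_m',e_m')$ in the same way from $X'$. If $X'$ lies in no plate of level $m$, take instead $e_m'=0$ and $z_m'=(x_\infty,0)$, where $|x_\infty|=3$. In all cases,
$$M=\sum_{m=0}^n\mu^mU^mM_mU^m,\qquad M_m=D^2G_{e_m}(z_m)-D^2G_{e_m'}(z_m').$$
Let $\delta_m$ and $\hat\delta_m$ be the quantities of Section 3 for the pair at level $m$, and let
$$\bar\delta_m=\min\{1,|(z_m,e_m)-(z_m',e_m')|\}.$$
Then $\delta_m\le\bar\delta_m\le R\delta_m$ and $|M_m|\le C\bar\delta_m$.

*The labels control earlier levels.* We claim that $\bar\delta_{m-1}\le\theta^{-1}\delta_m$ for $1\le m\le n$. If $X'$ lies in no plate of level $m$, then $\delta_m=1$. If the two words of length $m$ end in different letters, then $\delta_m\ge\theta$ by (4.2). If they end in the same letter, then
$$|z_{m-1}-z_{m-1}'|=\tau|z_m-z_m'|,\qquad|e_{m-1}-e_{m-1}'|=\theta^{-1}|e_m-e_m'|,$$
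and $\tau\le1/R$. The claim follows in each case.

For large $R$ we have $\mu\theta=c\omega R^{1/4}\ge2$. Summing a geometric series gives
$$\sum_{i<m}\mu^i|M_i|\le C\omega^{-1}R^{-1/4}\mu^m\delta_m\qquad(m\le n). \tag{4.4}$$

If $n=0$, Lemma 3 gives $\mathfrak h(M)\ge c\delta_0\ge cR^{-1}|M|$. For $n\ge1$ there are two cases.

*Case 1: $\{z_n,z_n'\}$ meets both $\Pi_1$ and $\Pi_2$.* By Lemma 2 and (4.4),
$$\mathfrak h(M)\ge\big(cR^{-1/5}-C\omega^{-1}R^{-1/4}\big)\mu^n\delta_n,\qquad|M|\le CR\mu^n\delta_n .$$
This proves the assertion when $R$ is large in terms of $\omega$.

*Case 2: $z_n,z_n'\notin\Pi_j$ for some $j$.* Write $(z,e)$, $(z',e')$ and $\hat\delta$ for the data at level $n-1$. Then $z\in\Pi^*$.

Suppose $H(z,e)$ vanishes for $z\notin\Pi$, and that its size and Lipschitz constant are at most $L$ for $|e|\le\varrho$. Then
$$H(z_n,e_n)=\sum_{b\in\mathcal A}H(S_b^{-1}z,\ \theta e+v_b),$$
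and likewise for the primed data. Each sum has at most one nonzero term. Therefore
$$|H(z_n,e_n)-H(z_n',e_n')|\le CL\big(\min\{1,|z-z'|/\tau\}+|e-e'|\big)\le CL\tau^{-1}\hat\delta. \tag{4.5}$$
Taking $H=D^2G_e$ gives $\mu|M_n|\le CR^2\hat\delta$. Together with $|M_{n-1}|\le CR\hat\delta$ and (4.4), this yields
$$|M|\le CR^2\mu^{n-1}\hat\delta .$$

Next, delete the waves with $l\in I_j$ from $G_e$, and let $H$ be the Hessian of the remaining function in the variables $(y_l)_{l\in I_j}$. The remaining function depends on these variables only through $y/R$, so we may take $L=CR^{-2}$. Outside $\Pi_j$, $H$ equals the corresponding block of $D^2G_e$. Since $U$ exchanges $x$ and $y$, (4.5) shows that the $(x_i)_{i\in I_j}$ block of $\mu UM_nU$ has norm at most
$$C\mu R^{-2}\tau^{-1}\hat\delta=C\omega\varrho^{-2}\hat\delta .$$
Now consider the same block of $U^{n-1}MU^{n-1}$. Lemma 3, applied at level $n-1$, and (4.4) give
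$$\mathfrak h(M)\ge\big(c-C\omega-C\omega^{-1}R^{-1/4}\big)\mu^{n-1}\hat\delta .$$
Fix $\omega$ with $C\omega\le c/4$, and then take $R$ large. This proves the assertion in Case 2. ∎

### 4.3 The equation

For $d\ge96$, regard $u_N$ and $u$ as functions on $B=B_{3\varrho}\subset\mathbb R^d$ that do not depend on the last $d-96$ variables. The matrices $M$ of Proposition 4 have rank at most $96$, so
$$\mathcal M^+(M)\ge\big(c\Lambda R^{-2}-\sqrt{96}\,\lambda\big)|M|\ge0$$
provided $\Lambda/\lambda\ge C_*R^2$, where $C_*$ is an absolute constant. Given a large ratio $\Lambda/\lambda$, define $R$ by $\Lambda/\lambda=C_*R^2$, and set
$$F_N(A)=\inf_{X'\in B}\mathcal M^+\big(A-D^2u_N(X')\big).$$
This operator is $(\lambda,\Lambda)$-elliptic, being a finite-valued infimum of such operators. For $A=D^2u_N(X)$, every term in the infimum is nonnegative and the term $X'=X$ vanishes. Thus $F_N(D^2u_N)=0$ in $B$.

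Choose $X_0\in B$ with $|x|=2\varrho$. It lies in no plate of positive level, so $A_0=D^2u_N(X_0)$ does not depend on $N$, and $F_N(A_0)=0$. By the Arzelà–Ascoli theorem, a subsequence of $(F_N)$ converges locally uniformly to a $(\lambda,\Lambda)$-elliptic operator $F$. By stability of viscosity solutions [CC, Proposition 2.9],
$$F(D^2u)=0\quad\text{in }B .$$

### 4.4 Irregularity of the solution

We first work in $\mathbb R^{96}$. Let $\mathbf n$ be the unit vector in the $x_2$ direction, and put $h_n=\varrho\tau^nU^n\mathbf n$. For $n\ge1$, let $E_n$ be the union of the plates of level $n+1$ whose word begins with the letter $0$. Then $E_n\subset\overline B_{2\varrho}$. By (4.1), $|E_n|\ge c_Rc_1^n$, where $c_R$ denotes a positive constant that may depend on $R$ but not on $n$.

Let $X\in E_n$, and let $S_a\Pi$ be the plate of level $n$ containing $X$. The point $S_a^{-1}X$ lies in some $S_b\Pi$, so the segment $\{S_a^{-1}X+t\mathbf n:\ |t|\le\varrho\}$ lies in $\Pi^*$. The last assertion of Lemma 3 gives
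$$\Delta^2_{h_n}w_n(X)\ge\tfrac12\varrho^2(\omega\tau)^n .$$
By (4.3), the levels below $n$ contribute at most $C\mu^{n-1}\tau^{2n}=C\mu^{-1}(\omega\tau)^n$ in absolute value to $\Delta_{h_n}^2u(X)$. The levels above $n$ contribute at most $C(\omega\tau)^{n+1}$. Hence, for large $R$,
$$\Delta^2_{h_n}u\ge\tfrac14\varrho^2(\omega\tau)^n\quad\text{on }E_n. \tag{4.6}$$

Define $\varepsilon_R$ by $\tau^{\varepsilon_R}=c_1\omega$. Since $c_1$, $\omega$ and $\varrho$ are absolute constants and $\Lambda/\lambda=C_*R^2$, we can choose $C_0$ and then $K_0$ so that
$$\varepsilon_R<\bar\varepsilon=\frac{C_0}{\log(\Lambda/\lambda)}<1 .$$

*Proof of (i).* By (4.6),
$$\|\Delta^2_{h_n}u\|_{L^1(B_{2\varrho})}\ge c_R(c_1\omega\tau)^n\ge c_R|h_n|^{1+\varepsilon_R},\qquad h_n\to0 .$$
By (K5) and Hölder's inequality, $u\notin W^{1+\varepsilon,q}_{\rm loc}$ for $\bar\varepsilon\le\varepsilon<1$ and $q\ge1$. If $Du$ were in $BV_{\rm loc}$, the left side would be $O(|h_n|^2)$. So $Du\notin BV_{\rm loc}$, which also covers $\varepsilon=1$.

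*Proof of (ii).* The set $\Sigma=\bigcap_nE_n$ is the image under $S_0$ of the self-similar set generated by the maps $S_b$. These maps have ratio $\tau$ and send $\Pi$ to disjoint subsets of $\Pi$. By the Moran–Hutchinson formula [H] and (4.1),
$$\dim_H\Sigma=\frac{\log\#\mathcal A}{\log(1/\tau)}\ge96-\varepsilon_R .$$
At every point of $\Sigma$, (4.6) gives $|h_n|^{-2}\Delta_{h_n}^2u\ge\mu^n/4\to\infty$. So $u$ has no second-order expansion there.

For $d>96$, take the products of $E_n$ and $\Sigma$ with $\overline B_\varrho\subset\mathbb R^{d-96}$. These lie in a fixed compact subset of $B$, and both conclusions follow in the same way.

Finally, subtract $\frac12X\cdot A_0X$ from $u$ and replace $F$ by $F(\cdot+A_0)$, so that $F(0)=0$. Then $(3\varrho)^{-2}u(3\varrho\,\cdot)$ is the required solution in $B_1$. ∎
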